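\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ee}{\mathbf e}
\newcommand{\di}{\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathrm E}
\newcommand{\Pb}{\mathrm P}
\newcommand{\1}{\mathbb I}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}

\title{Symmetric Diffusions\\ and Donsker Scaling Limits\\ of Lorentz Gases with Membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

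\begin{document}
\maketitle

\begin{abstract}
We study a particle moving among convex scatterers in the plane. The scatterers have uniformly bounded geometry and finite horizon. Their arrangement is otherwise arbitrary: neither periodicity nor statistical homogeneity is assumed. We classify the Donsker scaling limits of this deterministic motion. The rescaled trajectories are always tight, every limit point is a symmetric uniformly elliptic diffusion, and, up to a linear change of time, every such diffusion is a limit. We also show that a periodic arrangement can be changed at will on a \emph{membrane} of density zero without changing the limit. For two periodic media separated by such a membrane, the normal component converges to an oscillating skew Brownian motion whose permeability parameter is explicit and independent of the membrane.
\end{abstract}

\tableofcontents

\section{Introduction}

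Let $S$ be a centered random walk on $\mathbb Z$ with finite variance. By Donsker's theorem, $S([n\cdot])/\sqrt n$ converges to a Brownian motion. This limit is sensitive to defects. Harrison and Shepp \cite{HS} found that a change of the transition probabilities at one site can turn it into a skew Brownian motion (SBM). Pavlyukevich and Pilipenko \cite{PP} treated any finite membrane with integrable jumps and allowed different step laws on its two sides. They obtained an oscillating SBM, and a Walsh Brownian motion on several rays, with parameters given by the stationary laws of embedded chains. See also Peign\'e and Vo \cite{PV} and the survey \cite{Pil}.

One root of this subject is a question about a deterministic system. In the \emph{Lorentz gas} a particle moves along straight lines and is reflected by fixed convex scatterers. For periodic scatterers with finite horizon, Bunimovich and Sinai \cite{BS} proved convergence to a Brownian motion. In 1981 Sinai asked whether this survives a change of the scatterers in a bounded region, and Sz\'asz and Telcs \cite{ST} studied perturbed random walks as a model of the question. Dolgopyat, Sz\'asz and Varj\'u \cite{DSV} answered it affirmatively. They also obtained a SBM for a periodic strip with a small localized field. N\'andori and Sz\'asz \cite{NS} considered a wall with shrinking holes. These works rest on limit theorems for the periodic gas that governs the motion away from the defect.

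Much less is known without a periodic background. Lenci \cite{L} proved that a recurrent gas is ergodic, and Canestrari and Lenci \cite{CL} studied its mixing properties. Aimino and Liverani \cite{AL} and Demers and Liverani \cite{DL} established loss of memory in special random models. Recent surveys are \cite{DL2,Sz}. We know of no published result that gives even the order of the displacement for a general arrangement.

In this paper we determine which processes can be Donsker limits of a planar Lorentz gas. Let $X(k)$ be the position of the scatterer hit at the $k$-th collision. Under uniform bounds on the curvatures, the gaps and the horizon, we prove the following.
\begin{enumerate}
\item For every arrangement, and every sequence of arrangements, the processes $X([n\cdot])/\sqrt n$ are tight. Each limit point is a diffusion with generator
\[
\frac1{2\rho}\operatorname{div}(A\nabla),
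\]
where the matrix $A$ is symmetric and $A$, $\rho$ are bounded above and below (Theorem \ref{t:main}).
\item Conversely, every such diffusion is a limit, after a linear change of time (Theorem \ref{t:conv}).
\item In a region where the arrangement is periodic up to a set of density zero, $A$ and $\rho$ are those of the periodic gas (Theorem \ref{t:mem}).
\end{enumerate}
The third statement extends the answer to Sinai's question from bounded regions to all sets of density zero, and this condition cannot be relaxed to small positive density. It also gives a mechanical counterpart of the limit theorem of \cite{PP}. Suppose that two periodic media with perimeter densities $\rho_\pm$ and normal variances $\sigma_\pm^2$ meet along a line. Then the normal component converges to an oscillating SBM with
\[
\gamma=\frac{\rho_+\sigma_+-\rho_-\sigma_-}{\rho_+\sigma_++\rho_-\sigma_-},
\]
whatever membrane is placed between them (Corollary \ref{c:skew}).

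In our setting there is no Markov property and no homogeneous region to compare with. We work with the discounted future of the particle, conditioned on its past. This gives a martingale. The central step is a Poincar\'e inequality (Lemma \ref{l:P}) that bounds the local oscillation of the discounted future by the quadratic variation of that martingale. Together with time reversal it makes the methods of elliptic regularity available.

Several tools are adaptations of known ones. Lemmas \ref{l:growth} and \ref{l:match} are versions of the growth lemma for standard pairs \cite{CM} and of the matching of curves in Demers and Zhang \cite{DZ}, with densities of bounded variation as in Rychlik \cite{R}. Lemma \ref{l:exp} uses the monotone quadratic form of hyperbolic billiard theory \cite{LW}. The Poincar\'e inequality uses Hopf's argument and an idea from compensated compactness. The flux estimate is a sector condition in the sense of Varadhan \cite{V}. The H\"older estimate is Widman's hole filling \cite{W}, and Section \ref{s:mem} uses two-scale convergence \cite{N}. Theorems \ref{t:main} and \ref{t:conv} are modelled on results of Spagnolo \cite{Sp} and of Marino and Spagnolo \cite{MS} for elliptic equations.

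Time is always counted in collisions. We do not treat infinite horizon. Nor do we treat junctions of three or more channels, which would be needed for a Walsh limit with more than two rays.

Section \ref{s:def} introduces the gas and the limit processes. The results are stated in Section \ref{s:res} and illustrated in Section \ref{s:ex}. Sections \ref{s:main}, \ref{s:mem} and \ref{s:last} contain the proofs.

\section{Lorentz gases and symmetric diffusions}\label{s:def}

Fix $\kappa\in(0,1)$ and write $\ee(\alpha)=(\cos\alpha,\sin\alpha)$. A \emph{$\kappa$-table} is a family of compact convex subsets of $\R^2$, called scatterers, with the following properties.

\medskip\noindent
\textbf{A}$_1$. Let $q(\alpha)$ be the boundary point of a scatterer with outer normal $\ee(\alpha)$, and let $r(\alpha)$ be the radius of curvature there. Then $\kappa\le r\le1/\kappa$, $|r'|\le1/\kappa$ and $\Lip r'\le1/\kappa$.

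\noindent
\textbf{A}$_2$. Any two scatterers are at distance at least $\kappa$.

\noindent
\textbf{A}$_3$. Every segment of length $1/\kappa$ contains the center of a disc of radius $\kappa$ that lies in a scatterer.

\medskip
A \emph{table} is a $\kappa$-table for some $\kappa$. A periodic array of disjoint smooth scatterers with positive curvature is a table as soon as every line meets the interior of a scatterer. By the Arzel\`a--Ascoli theorem, every sequence of $\kappa$-tables has a subsequence that converges locally, in $C^3$, to a $\kappa$-table.

We label scatterers by their barycenters $x$ and denote the table, as well as the set of labels, by $\cT$. A particle leaving $q(\alpha)$ with velocity $\ee(\omega)$ has coordinates $(\omega,\alpha)\in\mathbb T^2=(\R/2\pi\mathbb Z)^2$. Put $\phi=\omega-\alpha$. The phase space $M$ is the disjoint union of the sets $M_x=\{\cos\phi>0\}\subset\mathbb T^2$, $x\in\cT$. The collision map $F$ is invertible almost everywhere and preserves the measure
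\[
\di\mu=b\,\di\omega\,\di\alpha,\qquad b=r(\alpha)\max(\cos\phi,0),
\]
see \cite{CM}. The mass $m(x)=\mu(M_x)$ is twice the perimeter of $x$. Let $\Pb_x=\mu|_{M_x}/m(x)$, and let $X(k)$, $k\in\mathbb Z$, be the label of the scatterer at the $k$-th collision. Time reversal gives
\begin{equation}\label{e:rev}
\mu(X(0)=x,\ X(k)=y)=\mu(X(0)=y,\ X(k)=x).
\end{equation}

We need Sinai's local ergodic theorem, in the form established by Lenci for aperiodic tables.

\begin{thm}[\cite{L}, Theorem 4.3 and Step 3 of the proof of Lemma 4.5]\label{t:L}
Let $h$ be a measurable function on $M_x$. Suppose that, within a set of full measure, $h$ takes equal values at any two points with the same future $(X(k))_{k\ge0}$ or the same past $(X(k))_{k\le0}$. Then $h$ is constant almost everywhere.
\end{thm}

The cited theorem joins almost any two points near a given point by a chain of local stable and unstable manifolds, with corners in a prescribed set of full measure. It applies near all but countably many points of $M_x$, and these form a connected set. Points of a stable or unstable manifold share their future or past, respectively. This part of \cite{L} does not use recurrence.

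An \emph{elliptic pair} $(A,\rho)$ consists of a measurable field of symmetric matrices and a measurable function on $\R^2$, both bounded above and below by positive constants. The Dirichlet form
\begin{equation}\label{e:form}
\cE(u,u)=\frac12\int\langle A\nabla u,\nabla u\rangle\,\di\xi,\qquad u\in H^1(\R^2),
\end{equation}
on $L^2(\rho\,\di\xi)$ defines a diffusion $Y^{A,\rho}$, see \cite{FOT}. By the De Giorgi--Nash theory it has a Feller version, and we always use that version. For a constant pair it is a Brownian motion with covariance $A/\rho$.

\section{Convergence to symmetric diffusions and SBM}\label{s:res}

We say that $\kappa$-tables $\cT_n$ \emph{converge to} an elliptic pair $(A,\rho)$ if two conditions hold. First,
\[
m_n:=\frac1n\sum_{x\in\cT_n}m(x)\delta_{x/\sqrt n}\to\rho\,\di\xi\quad\text{vaguely}.
\]
Second, whenever $x_n\in\cT_n$ and $x_n/\sqrt n\to\xi$, the process $X([n\cdot])/\sqrt n$ on $\cT_n$ under $\Pb_{x_n}$ converges weakly in $D([0,\infty),\R^2)$ to $Y^{A,\rho}$ started at $\xi$. The index $n$ may run through any infinite set of positive integers.

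\begin{thm}\label{t:main}
Every sequence of $\kappa$-tables has a subsequence that converges to an elliptic pair $(A,\rho)$. The upper and lower bounds on $A$ and $\rho$ depend only on $\kappa$.

If the table does not depend on $n$, then along this subsequence $X([n\cdot])/\sqrt n$ converges to $Y^{A,\rho}$ started at $0$, for every initial distribution that is absolutely continuous with respect to $\mu$.
\end{thm}

Next we identify the coefficients. Let $\cT^0$ be a periodic table and $O\subset\R^2$ an open set. We say that $\cT_n$ \emph{agrees with $\cT^0$ on $O$ up to a membrane} if, for every compact $K\subset O$, only $o(n)$ scatterers in $\sqrt nK$ belong to one of the two tables and not to the other.

\begin{thm}\label{t:mem}
For every periodic table $\cT^0$ there is a constant pair $(A^0,\rho^0)$ with the following property. If $\kappa$-tables $\cT_n$ converge to $(A,\rho)$ and agree with $\cT^0$ on $O$ up to a membrane, then $(A,\rho)=(A^0,\rho^0)$ almost everywhere in $O$.
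\end{thm}

Taking $\cT_n=\cT^0$ shows that $\Sigma^0=A^0/\rho^0$ is the covariance matrix of Bunimovich and Sinai. The number $\rho^0$ is twice the perimeter per unit area.

\begin{corl}\label{c:skew}
Let $\cT$ be a table and let the initial distribution be absolutely continuous.
\begin{enumerate}
\item Suppose that $\cT$ differs from a periodic table $\cT^0$ in $o(t^2)$ scatterers of the disc $\{|\xi|\le t\}$, as $t\to\infty$. Then $X([n\cdot])/\sqrt n$ converges to the Brownian motion with covariance $\Sigma^0$.
\item Suppose that $\cT$ agrees with periodic tables $\cT^\pm$ on the half-planes $\{\pm\xi_1>0\}$ up to a membrane. Then $X([n\cdot])/\sqrt n$ converges to the diffusion $Y$ whose pair equals $(\rho_\pm\Sigma_\pm,\rho_\pm)$ on these half-planes. With $\sigma_\pm^2=(\Sigma_\pm)_{11}$, the process $Y_1/\sigma_{\sgn Y_1}$ is a SBM with
\begin{equation}\label{e:gamma}
\gamma=\frac{\rho_+\sigma_+-\rho_-\sigma_-}{\rho_+\sigma_++\rho_-\sigma_-}.
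\end{equation}
\end{enumerate}
\end{corl}

Our last result completes the classification.

\begin{thm}\label{t:conv}
There is a constant $c_*>0$ such that every elliptic pair with $\rho A\ge c_*I$ almost everywhere is the limit of a sequence of $\kappa$-tables, for some $\kappa$.
\end{thm}

Multiplying $A$ by a constant changes the time of $Y^{A,\rho}$ linearly. Hence, up to such a change, the Donsker limits of Lorentz gases satisfying \textbf{A}$_1$--\textbf{A}$_3$ are exactly the symmetric uniformly elliptic diffusions.

\section{Examples}\label{s:ex}

Different tables can always be glued along a curve by changing them within a bounded distance from it, see Lemma \ref{l:glue}.

\begin{expl}\label{ex:hex}
Let $\cT^*$ consist of discs of radius $0.45$ centered at the points of the triangular lattice with spacing $1$. By rotational symmetry its pair has the form $(a_*I,\rho_*)$. Dilation by $\ell$ gives the pair $(\ell a_*I,\rho_*/\ell)$. Thus, with $c_*=a_*\rho_*$, every constant pair $(tI,c_*/t)$, $t>0$, belongs to a periodic table. If two dilations of $\cT^*$ are glued along a line, then $\rho_+\sigma_+=\rho_-\sigma_-$ and $\gamma=0$, although the variances differ.
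\end{expl}

\begin{expl}
For random walks with the same step law on both sides, a membrane can produce any $\gamma\in(-1,1)$, see \cite{HS,PP}. In contrast, \eqref{e:gamma} gives $\gamma=0$ whenever $\cT^+=\cT^-$. If $\cT^+$ is a rotation of $\cT^-$, then $\gamma=(\sigma_+-\sigma_-)/(\sigma_++\sigma_-)$.
\end{expl}

\begin{expl}
Divide the plane into finitely many sectors, fill each with a periodic table, and glue. The limit is the diffusion with the corresponding piecewise constant pair. If one sector is thin and carries $2\cT^*$, and its complement carries $\cT^*$, then the limit is not a Brownian motion. So the density zero in Corollary \ref{c:skew} cannot be replaced by a small positive density.
\end{expl}

\begin{expl}
Let $t_{j+1}/t_j\to\infty$ and fill the annuli $\{t_j<|\xi|<t_{j+1}\}$ alternately with $\cT^*$ and $2\cT^*$. Apply Theorem \ref{t:mem} with $O=\R^2\setminus\{0\}$ along $n=[t_jt_{j+1}]$. Even and odd $j$ give two different Brownian limits. Hence subsequences are needed in Theorem \ref{t:main} even for a single table.
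\end{expl}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

The proof has seven steps. Constants $c,C$ depend only on $\kappa$, unless an index shows otherwise. So does $\theta\in(0,1)$, which is increased finitely many times in Steps 1 and 2 and is then fixed. Put $L=10/\kappa$. Then $|X(1)-X(0)|\le L$, and every point of the plane is within $L/3$ of $\cT$.

\medskip\noindent
\textbf{Step 1.} We study the evolution of diverging beams of rays.

Consider a graph $W=\{(\omega,\alpha(\omega))\colon\omega\in I\}\subset M_x$ over an interval $I$, with $0\le\alpha'\le1/2$. Write $|W|=|I|\le2\pi$ and $\ee^\perp(\omega)=\ee(\omega+\pi/2)$, and put
\[
p=\langle q,\ee^\perp(\omega)\rangle,\qquad R=b\alpha'.
\]
Since $q'(\alpha)=r\ee^\perp(\alpha)$, we have $p'=R-\langle q,\ee(\omega)\rangle$. So at distance $t$ from the scatterer the rays of $W$ move sideways with speed $R+t$ as $\omega$ varies. In particular:
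\begin{itemize}
\item[(T)] if a ray nearly touches a scatterer in front of it, then its signed distance from the parallel tangent has $\omega$-derivative at least $\kappa/2$.
\end{itemize}

The \emph{target} of a ray is the scatterer it hits next. We give the index $1$ to quantities at that collision and denote the flight length by $\tau$. The reflection law reads $\omega_1=2\alpha_1-\omega+\pi$, and $b_1\,\di\alpha_1=-(R+\tau)\,\di\omega$. Thus, on an interval with a fixed target,
\begin{equation}\label{e:J}
J:=\Big|\frac{\di\omega_1}{\di\omega}\Big|=1+\frac{2(R+\tau)}{b_1},\qquad
\alpha_1'=\frac{1-J^{-1}}2,\qquad
R_1=\frac{b_1(R+\tau)}{2(R+\tau)+b_1}.
\end{equation}
Here $J\ge\Lambda:=1+\kappa^2$ and $\partial R_1/\partial R=J^{-2}$. The functions $b_1$ and $\tau$ are $C$-Lipschitz in $\omega_1$. Hence, for some $C_0$,
\[
\Lip R_1\le C_0+\Lambda^{-3}\Lip R,\qquad \Lip\alpha_1'\le C_0(1+\Lip R).
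\]
Put $K_0=2C_0/(1-\Lambda^{-3})$ and $K_1=C_0(1+K_0)$. Choose $K_2\ge K_0$ so that $\Lip\alpha'\le K_1$ implies $\Lip R\le K_2$. We call $W$ a \emph{front} if $\Lip R\le K_2$, and a \emph{regular front} if $\Lip\alpha'\le K_1$.

Images of fronts consist of fronts. These are regular after $k\ge k_0$ collisions, where $k_0$ depends only on $\kappa$. Images of \emph{vertical} fronts, those with $\alpha'=0$, are always regular. A small translate in $\mathbb T^2$ of a regular front, intersected with $M_x$, is a regular front.

A \emph{mixture} is a measure written as $\int\di\omega|_W\,\Pi(\di W)$, where $\Pi$ is a measure on fronts. Its \emph{weight} is the total mass of $\Pi$. Let $h\ge0$ be a function on a front, and let $\Var h$ be its total variation, including the jumps to zero at the endpoints. The level sets of $h$ show that $h\,\di\omega$ is a mixture of weight $\frac12\Var h$. Restricting $h$ to a subinterval does not increase this weight. In particular, $\mu|_{M_x}$ is a mixture of vertical fronts of weight at most $C$.

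\begin{lem}\label{l:growth}
\textup{(i)} The map $F^k$ sends a mixture of weight $Z$ and mass $m$ to a mixture of weight at most $\theta^kZ+Cm$. Each of its fronts is the image of a subinterval of one original front.

\textup{(ii)} Let $k\ge0$, and let $S\subset M_x$ be determined by $X(-j),\dots,X(k)$. Then $F^k_*(\mu|_S)$ is a mixture of regular fronts of weight at most $C$. On each of them $X(-j-k),\dots,X(0)$ are constant.
\end{lem}

\begin{proof}
(i) It suffices to show that the image of one front has weight at most $\theta+C|W|$. We cut $W$ into at most $1+|W|/\delta$ parts of length at most $\delta$, with $\delta$ small, and show that each part gives weight at most $\theta$.

The rays of such a part stay within $C\delta$ of each other over the length of a flight. This is much less than the widths of the scatterers and the gaps between them. So there are at most $C$ targets, and the rays meet them in the same order. By (T), the rays that meet a given one form an interval containing an end of $I$. Hence the rays with a given target form an interval, which we call a \emph{piece}.

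The image of a piece has length at most $C\sqrt\delta$. It carries the density $J^{-1}=1-2\alpha_1'$, which is $C$-Lipschitz. If some ray hits its target with $\cos\phi_1\ge C\sqrt\delta$, for $C$ large, then all the rays meet this scatterer. That happens for at most one target, since such a target hides those behind it. On all other pieces $J^{-1}\le Cb_1\le C\sqrt\delta$. The total weight is thus at most $\Lambda^{-1}+C\sqrt\delta<1$.

(ii) Write $\mu$ as a mixture of vertical fronts and apply $F^j$, which preserves $\mu$. Let $Z_j(t)$ be the resulting weight on the scatterers within distance $t$ of $x$. Then $Z_j(t)\le\theta Z_{j-1}(t+L)+C(t+L)^2$, so $Z_j(0)\le C$. Now apply $F^k$ to the fronts on $x$ and keep those lying in $F^kS$.
\end{proof}

For fronts $W,\wt W$ on the same scatterer and over the same interval, put
\[
d(W,\wt W)=d_1+\ve d_2+\ve^2d_3,
\]
where $d_1,d_2,d_3$ are the suprema of $|p-\wt p|$, $|\alpha-\wt\alpha|$ and $|R-\wt R|$.

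\begin{lem}\label{l:match}
There are $\ve,d_0>0$ such that, whenever $d=d(W,\wt W)\le d_0$,
\[
F_*(\di\omega|_W-\di\omega|_{\wt W})=\int(\di\omega|_{W_1}-\di\omega|_{\wt W_1})\,\Pi(\di W_1,\di\wt W_1)+\nu .
\]
Here $d(W_1,\wt W_1)\le\theta d$, and the mixture of the $W_1$ has weight at most $\theta+C|W|$ and mass at most $|W|$. The signed measure $\nu$ has total mass zero. It is a sum of at most $C$ measures $h\,\di\omega$ on fronts, with $\Var h\le C$ and $\int|h|\,\di\omega\le C\sqrt d$.
\end{lem}

\begin{proof}
Cut $I$ as in the previous proof. Take the pieces of $W$ and $\wt W$ with a given target, and a value $\omega_1$ common to their images. Let it come from $\omega$ and $\wt\omega$, respectively.

Move the reflection point from $\alpha_1$ to $\wt\alpha_1$, keeping $\omega_1$ fixed. The incoming direction $\omega^*=2\alpha_1^*-\omega_1+\pi$ then moves from $\omega$ to $\wt\omega$. The quantity
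$\langle q_1(\alpha_1^*),\ee^\perp(\omega^*)\rangle-p(\omega^*)$
changes from $0$ to $\wt p(\wt\omega)-p(\wt\omega)$. Its derivative in $\alpha_1^*$ is
\[
-\big(b_1+2R+2\langle q_1-q,\ee(\omega^*)\rangle\big).
\]
For small $\delta$ and $d_0$ this has modulus at least $b_1+\kappa\ge\Lambda b_1$. Meanwhile $p_1$ has derivative $b_1$. Therefore
\[
|\wt p_1-p_1|\le\Lambda^{-1}d_1,\qquad|\wt\alpha_1-\alpha_1|+|\wt\omega-\omega|\le Cd_1 .
\]
It follows that $|\wt\tau-\tau|+|\wt b_1-b_1|\le C(d_1+d_2)$. By \eqref{e:J},
\[
|\wt R_1-R_1|\le\Lambda^{-2}d_3+C(d_1+d_2),\qquad|\wt J^{-1}-J^{-1}|\le C(d_1+d_2+d_3).
\]
So for small $\ve$ the two images are at distance at most $\theta d$ over their common interval.

Parallel rays of $W$ and $\wt W$ have different targets only if they are within $Cd$ of a tangency. By (T), this concerns a set of $\omega$ of measure at most $Cd$. Two rays at distance $\eta$ that hit the same scatterer do so at points at most $C\sqrt\eta$ apart. Hence the two image intervals differ by a set of length at most $C\sqrt d$.

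On the common interval, give both images the density $J^{-1}$ and decompose it into level sets. This defines $\Pi$, whose weight was estimated in Lemma \ref{l:growth}. What remains is $\nu$.
\end{proof}

\medskip\noindent
\textbf{Step 2.} We show that the itinerary determines the point with exponential precision.

\begin{lem}\label{l:exp}
Two points of $M$ with the same $X(k)$, $|k|\le j$, are at distance at most $C\theta^j$.
\end{lem}

\begin{proof}
Let $w_k$ and $\eta_k$ be the differences of the two positions and of the two outgoing velocities at the $k$-th collision. Put $Q_k=\langle\eta_k,w_k\rangle$.

A reflection adds $2\cos\phi_k$ times the outer normal to the velocity. By uniform convexity, $\langle\eta_k-\eta_{k-1},w_k\rangle\ge\kappa\cos\phi_k|w_k|^2$. Also $\langle\eta_{k-1},w_k-w_{k-1}\rangle=\frac12(\tau+\wt\tau)|\eta_{k-1}|^2$, where $\tau,\wt\tau$ are the two flight lengths. Thus
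\begin{equation}\label{e:Q}
Q_k-Q_{k-1}\ge\kappa\cos\phi_k|w_k|^2+\kappa|\eta_{k-1}|^2,\qquad|k|\le j.
\end{equation}
Among any $j_0=[2/\kappa^2]+2$ consecutive collisions there is one with $\cos\phi_k\ge c$. Otherwise the trajectory would follow a segment of length $1/\kappa$ closely, contrary to \textbf{A}$_3$. At such a collision
\[
|Q_{k-1}|\le|\eta_{k-1}||w_k|+C|\eta_{k-1}|^2\le C(Q_k-Q_{k-1}).
\]
So a positive $Q_k$ grows exponentially forwards in time, and a negative one grows exponentially in modulus backwards in time. Since $Q$ is bounded, $Q_k$ is exponentially small in $j$ for $|k|\le j_0+1$.

By \eqref{e:Q}, the same holds for all $\eta_k$ with $|k|\le j_0$, and for $w_k$ with some $k\in(-j_0,0]$. The point where a ray hits a given scatterer is a $\frac12$-H\"older function of the ray. Hence $w_0$ is exponentially small too.
\end{proof}

\medskip\noindent
\textbf{Step 3.} We introduce the resolvent and estimate its integrals over fronts. Fix $a>0$ with $e^{aL}=\theta^{-1/1000}$.

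Let $f$ be a bounded function on $\cT$, let $\lambda\in(0,1]$ and $z=1/(1+\lambda)$. Let $\cP=\sigma(X(k),\,k\le0)$. Define
\[
V=(1-z)\sum_{k\ge0}z^kf(X(k)),\qquad u(x)=\E_xV,\qquad v=\E[V\,|\,\cP],
\]
where the conditional expectation is taken on each $M_x$. Put $\psi=v-u(X(0))$ and $\Delta=v\circ F-v$. Note that $v\circ F^k$ is the conditional expectation of $V\circ F^k$ given $X(j)$, $j\le k$. Therefore
\begin{equation}\label{e:mart}
V\circ F-V=\lambda\big(V-f(X(0))\big),\qquad\E[\Delta\,|\,\cP]=\lambda\big(v-f(X(0))\big).
\end{equation}
We measure the local oscillation of $V$ by
\[
N(x)=\lambda|f(x)-u(x)|+\sup_W\Big|\int_W(V-u(x))\,\di\omega\Big|,\qquad
g(\xi)=\sup_{y\in\cT}e^{-a|y-\xi|}N(y).
\]
The first supremum is over the regular fronts on scatterers within distance $L$ of $x$. Clearly $g(\xi)\le e^{a|\xi-\xi'|}g(\xi')$.

Vertical fronts show that $|u(y)-u(x)|\le CN(x)$ for $|y-x|\le L$. Any two scatterers are joined by a chain with steps at most $L$ that follows the segment between them. We extend $u$ to $\R^2$ by a $C$-Lipschitz partition of unity whose element at $y$ equals $1$ at $y$ and vanishes beyond distance $L/2$. Then
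\begin{equation}\label{e:grad}
|\nabla u|\le Cg.
\end{equation}

\begin{lem}\label{l:front}
Let $W$ be a front on $x$.

\textup{(i)} The modulus of $\int_W(V-u(x))\,\di\omega$ is at most $C|W|^{3/4}g(x)$. For every $p>1$ it is also at most $C_p|W|^{1-1/p}\sup g$.

\textup{(ii)} If $\wt W$ is a front on $x$ over the same interval, then
\[
\Big|\int_WV\,\di\omega-\int_{\wt W}V\,\di\omega\Big|\le Cd(W,\wt W)^{3/8}g(x).
\]

\textup{(iii)} Let $w=1$ or $w=b$, and put $V_w=w(V-u(x))\1_{M_x}$ on $\mathbb T^2$. If $W$ is regular and $h\in\R^2$ is small, then
\[
\Big|\int_W\big(V_w(\cdot+h)-V_w\big)\,\di\omega\Big|\le C\min(|h|^{3/8},|W|^{3/4})\,g(x).
\]
\end{lem}

\begin{proof}
(i) For $k\ge k_0$ write
\[
V-u(x)=(1-z)\sum_{j<k}z^j\big(f(X(j))-u(x)\big)+z^k\big(V\circ F^k-u(x)\big).
\]
By Lemma \ref{l:growth}, the integral over $W$ has modulus at most
\[
Ck(\theta^k+|W|)\max_{|y-x|\le(k+1)L}N(y).
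\]
Take the least $k\ge k_0$ with $\theta^k\le|W|$.

By H\"older's inequality, a mixture on $x$ of weight $Z$ and mass $m$ now integrates $V-u(x)$ to at most $CZ^{1/4}m^{3/4}g(x)$ in modulus. In particular, for a signed function $h$ on $W$,
\begin{equation}\label{e:BV}
\Big|\int_W(V-u(x))h\,\di\omega\Big|\le C(\Var h)^{1/4}\Big(\int|h|\,\di\omega\Big)^{3/4}g(x).
\end{equation}

(ii) By (i) we may assume $d=d(W,\wt W)\le d_0$. The difference equals $z\int V\,\di F_*(\di\omega|_W-\di\omega|_{\wt W})$. Apply Lemma \ref{l:match} repeatedly. After $k$ applications the pairs lie within $kL$ of $x$, are at distance at most $\theta^kd$, and have total weight at most $C$. The measures $\nu$ produced by the next application have zero mass. By \eqref{e:BV} they contribute at most $C(\theta^kd)^{3/8}e^{akL}g(x)$, which is summable in $k$. The pairs left after $k$ applications contribute at most $Cz^k\sup|f|$, which tends to zero.

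(iii) The bound by $|W|^{3/4}$ follows from \eqref{e:BV}. The intervals of $W$ and $(W+h)\cap M_x$ differ by a set of length at most $C|h|$. Over their intersection the two fronts are at distance at most $C|h|$. The values of $w$ along them are $C$-Lipschitz and differ by at most $C|h|$. Apply \eqref{e:BV} to the ends and to this difference. Apply (ii) to the level sets of $w$ on the common part.
\end{proof}

Lemmas \ref{l:growth}(ii) and \ref{l:front}(i) give $|\int_S\psi\,\di\mu|\le C\mu(S)^{3/4}g(x)$ for sets $S\subset M_x$ determined by a finite past. By approximation this holds for all $S\in\cP$, $S\subset M_x$. Taking $S=\{\pm\psi>t\}$, we obtain
\begin{equation}\label{e:psi}
\Pb_x(|\psi|>t)\le C(g(x)/t)^4,\qquad\E_x\psi^2\le Cg(x)^2.
\end{equation}
The same argument at time $k$, with the second bound in Lemma \ref{l:front}(i), gives for all $p>1$ and $k\ge0$
\begin{equation}\label{e:psip}
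\E_x|\psi\circ F^k|^p\le C_p(\sup g)^p.
\end{equation}

\medskip\noindent
\textbf{Step 4.} We prove the Poincar\'e inequality. Define the local energy
\[
\cD(y)=\int_{M_y}\Delta^2\,\di\mu+\lambda^2|f(y)-u(y)|^2 .
\]

\begin{lem}\label{l:P}
For every $\ve>0$ there is $K_\ve$ such that, for all $\kappa$-tables, all bounded $f$, all $\lambda\le1/K_\ve$ and all $x$,
\[
N(x)\le\ve g(x)+K_\ve\sum_{|y-x|\le K_\ve}\cD(y)^{1/2}.
\]
\end{lem}

\begin{proof}
Suppose not. We may translate the table, add a constant to $f$ and multiply $f$ by a constant. This yields a sequence of examples with
\[
x=0,\quad u(0)=0,\quad g(0)=1,\quad N(0)\ge\ve,\quad\lambda\to0,
\]
in which $\cD\to0$ locally uniformly. We omit the index of the sequence, and $o(1)$ refers to it.

We have $g(y)+|u(y)|+\|v\|_{L^2(M_y)}\le Ce^{a|y|}$. Also $\lambda f\to0$ locally uniformly. Passing to a subsequence, we assume that the tables converge locally to a $\kappa$-table. We identify the phase spaces of corresponding scatterers through the coordinates $(\omega,\alpha)$. We also assume that $v$ converges weakly in each $L^2(M_y)$ to a function $v_\infty$.

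\smallskip
1. We claim that, for fixed $y$,
\begin{equation}\label{e:flat}
\int_S(V-v)h\,\di\mu\to0
\end{equation}
uniformly over $S\in\cP$ with $S\subset M_y$, and over functions $h$ with $\sup|h|+\Lip h\le1$.

It suffices to consider sets $S$ determined by a finite past. Fix $k$. By Lemma \ref{l:exp} there is a function $h_k$ of $X(-k),\dots,X(k)$ with $|h-h_k|\le C\theta^k$. We have $V=z^kV\circ F^k+o(1)$ uniformly on $M_y$. Since $\cD\to0$, also $v=z^kv\circ F^k+o(1)$ in $L^2(M_y)$. The function $\1_Sh_k$ depends only on $X(j)$, $j\le k$. Hence the integral in \eqref{e:flat} equals
\[
z^k\int_S(V\circ F^k-v\circ F^k)(h-h_k)\,\di\mu+o(1).
\]
The term with $v$ is at most $C_y\theta^k+o(1)$. For the term with $V$, represent $F^k_*(\mu|_S)$ as in Lemma \ref{l:growth}(ii), with $j\ge k$. On each of its fronts $h_k\circ F^{-k}$ is constant. The preimage of the front has length at most $C\Lambda^{-k}$, so $(h-h_k)\circ F^{-k}$ has variation at most $C\theta^k$. By \eqref{e:BV} this term is at most $C_y\theta^ke^{akL}$. Letting $k\to\infty$ proves the claim.

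\smallskip
2. We show that $v_\infty$ has some regularity. On the torus of $y$ put $\wt V=b(V-u(y))$ and $\wt v=b\psi$, extended by zero. Let $(\cdot,\cdot)$ and $\|\cdot\|$ refer to Lebesgue measure on $\mathbb T^2$.

Decompose $\psi$ into the sets $\{\pm\psi>t\}\in\cP$. Lemma \ref{l:growth}(ii), Lemma \ref{l:front}(iii) and \eqref{e:psi} give
\begin{align*}
|(\wt V(\cdot+h)-\wt V,\wt v)|
&=\Big|\int_{M_y}(\wt V(\cdot+h)-\wt V)\psi\,\di\mu\Big|\\
&\le Cg(y)\int_0^\infty\min\big(|h|^{3/8},(g(y)/t)^3\big)\,\di t\le C|h|^{1/4}g(y)^2 .
\end{align*}
Let $\eta_\delta$ be a standard even mollifier, supported in the disc of radius $\delta$, with Fourier coefficients in $[0,1]$. Averaging over $h$ we get
\[
|(\wt V,\wt v-\eta_\delta*\wt v)|\le C\delta^{1/4}g(y)^2 .
\]
Next, $(\wt V-\wt v,\eta_\delta*\wt v)\to0$ by \eqref{e:flat}, since the functions $\eta_\delta*\wt v$ are uniformly Lipschitz. Also
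\[
(\wt V-\wt v,\wt v)=\int_{M_y}(V-v)b\psi\,\di\mu\to0 .
\]
To see this, use the same decomposition of $\psi$ and \eqref{e:flat}. The integrand in $t$ is dominated by $C_y\min(1,t^{-3})$.

Finally, $\|\wt v-\eta_\delta*\wt v\|^2\le(\wt v,\wt v-\eta_\delta*\wt v)$ by Parseval's identity. So the weak limit $\wt v_\infty=b(v_\infty-\E_yv_\infty)$ satisfies
\begin{equation}\label{e:frac}
\|\wt v_\infty-\eta_\delta*\wt v_\infty\|^2\le C\delta^{1/4}e^{2a|y|},\qquad\|\wt v_\infty\|\le Ce^{a|y|}.
\end{equation}

\smallskip
3. We show that $v_\infty=0$. For continuous $h$ with compact support,
\[
\int vh\,\di\mu=\int(v\circ F)(h\circ F)\,\di\mu=\int v\,(h\circ F)\,\di\mu+o(1).
\]
The collision maps converge almost everywhere to that of the limit table. Hence $v_\infty\circ F=v_\infty$ on the limit table, where we now work.

For $k\in\mathbb Z$ put $\delta_k=\theta^{|k|/8}$ and $t_k=\theta^{|k|/200}$. Call a point \emph{$k$-good} if $b\ge t_k$ and $|\wt v_\infty-\eta_{\delta_k}*\wt v_\infty|\le t_k^2$ at that point. At time $k$ an orbit from $M_x$ is on one of at most $Ck^2$ scatterers. By \eqref{e:frac} and the invariance of $\mu$, it fails to be $k$-good on a set of measure at most
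\[
C_xk^2\big(t_k+t_k^{-4}\theta^{|k|/32}e^{2aL|k|}\big).
\]
This is summable. So almost every orbit is $k$-good at time $k$ for all large $|k|$.

Take two such orbits with the same future, along which $v_\infty$ is constant. At time $k>0$ they are on the same scatterer $y$, at distance at most $C\theta^k$. At both points $v_\infty-\E_yv_\infty$ is within $t_k$ of $(\eta_{\delta_k}*\wt v_\infty)/b$. The two values of this quotient differ by at most $C_x\theta^k\delta_k^{-2}t_k^{-2}e^{aLk}$, which tends to zero. So $v_\infty$ has the same value on both orbits. The same argument applies to orbits with the same past.

By Theorem \ref{t:L}, $v_\infty$ is constant on each $M_y$. By invariance, the constants agree on two scatterers joined by a non-tangent flight. Following a generic segment, we can connect any two scatterers by a chain of such flights. So $v_\infty$ is constant, and the constant is $\lim u(0)=0$.

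\smallskip
4. Let $W$ be a regular front on $y$, where $|y|\le L$. Note that $u(y)\to0$. Remove from $W$ the ends where $\cos\phi<2\delta$, and replace $(V-u(y))\1_{M_y}$ by its convolution with $\eta_\delta$. By Lemma \ref{l:front}, this changes $\int_W(V-u(y))\,\di\omega$ by at most $C\delta^{3/8}$.

On the rest of $W$, the values of the convolution have the form $\int_{M_y}(V-u(y))h\,\di\mu$, with $\sup|h|+\Lip h\le C_\delta$. They tend to zero uniformly, by \eqref{e:flat} and because $v_\infty=0$. Thus $\limsup N(0)\le C\delta^{3/8}$ for every $\delta$, a contradiction.
\end{proof}

Let $\zeta>0$ be a function on $\R^2$ with $\zeta(\xi)\le Ke^{a|\xi-\xi'|}\zeta(\xi')$ and $\int\zeta g^2\,\di\xi<\infty$. Since $g(\xi)^2\le\sum_ye^{-2a|y-\xi|}N(y)^2$, we have
\[
\int\zeta g^2\,\di\xi\le C_K\sum_y\zeta(y)N(y)^2,\qquad\sum_y\zeta(y)g(y)^2\le C_K\int\zeta g^2\,\di\xi .
\]
Apply Lemma \ref{l:P} with a small $\ve$ and absorb the term with $g$. For $\lambda\le c_K$ we obtain
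\begin{equation}\label{e:WP}
\int\zeta g^2\,\di\xi\le C_K\sum_y\zeta(y)\cD(y).
\end{equation}

\medskip\noindent
\textbf{Step 5.} We derive energy estimates and deduce that $u$ is H\"older continuous.

For a finitely supported function $\chi$ on $\cT$ write $\chi_k=\chi(X(k))$, $u_k=u(X(k))$ and
$|\nabla\chi|(x)=\max_{|y-x|\le L}|\chi(y)-\chi(x)|$.
Let $H$ be a bounded function on $M$ and $h$ a function on $\cT$. The invariance of $\mu$ and \eqref{e:rev} give
\begin{equation}\label{e:parts}
\int\chi_0(H\circ F-H)\,\di\mu=\int(\chi_0-\chi_1)\Big(H\circ F-\frac{h(X(0))+h(X(1))}2\Big)\,\di\mu .
\end{equation}
Take $H=V$ and $h=u$. By \eqref{e:mart},
\begin{equation}\label{e:flux}
\lambda\sum_x\chi(x)(f(x)-u(x))m(x)=\int(\chi_1-\chi_0)\Big(V\circ F-\frac{u_0+u_1}2\Big)\,\di\mu .
\end{equation}
On the right we may replace $V\circ F$ by $v\circ F=u_1+\psi\circ F$. By \eqref{e:psi}, the part of the integral over $M_x$ is then at most $C|\nabla\chi|(x)g(x)$ in modulus.

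Next let $|f|\le1$, $|t|\le1$ and $\chi\ge0$. Take $H=(v-t)^2$ and $h=(u-t)^2$. Then $H\circ F-H=\Delta^2+2(v-t)\Delta$, and \eqref{e:mart}, \eqref{e:psi}, \eqref{e:parts} yield
\begin{equation}\label{e:cacc}
\sum_x\chi(x)\cD(x)\le C\sum_x|\nabla\chi|(x)\big(|u(x)-t|g(x)+g(x)^2\big)+C\lambda\sum_x\chi(x).
\end{equation}

Finally, let $f$ be finitely supported. Then $v$ and $g$ decay exponentially. The identity $\int(v^2\circ F-v^2)\,\di\mu=0$ and Jensen's inequality give
\[
\int\Delta^2\,\di\mu=2\lambda\int v\,(f(X(0))-v)\,\di\mu\le2\lambda\sum_xu(f-u)m .
\]
The map $f\mapsto u$ is a contraction in $\ell^2(m)$. So \eqref{e:WP} with $\zeta=1$ shows that, for small $\lambda$,
\begin{equation}\label{e:energy}
\int g^2\,\di\xi\le C\lambda\sum_xu(f-u)m+C\lambda^2\sum_xf^2m .
\end{equation}

\begin{lem}\label{l:hol}
There is $\beta=\beta(\kappa)\in(0,1)$ such that, for $|f|\le1$,
\[
\sup g\le C\lambda^{\beta/2},\qquad|u(\xi)-u(\xi')|\le C\big(\sqrt\lambda\,|\xi-\xi'|\big)^\beta .
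\]
\end{lem}

\begin{proof}
Since $g\le C$, we may assume that $\ell=\lambda^{-1/2}$ is large. Choose any point as the origin and put $t_j=10L\cdot2^j$. Let
\[
\Omega_j=\{t_j/2\le|\xi|\le3t_j\},\qquad I_j=\int_{\Omega_j}g^2\,\di\xi,\qquad E_j=\sum_{|y|\le t_j}\cD(y).
\]
Use \eqref{e:cacc} with a linear cutoff between the radii $t_j$ and $2t_j$, and with $t$ equal to the mean of $u$ over $\Omega_j$. By \eqref{e:grad} and the classical Poincar\'e inequality on an annulus, the first sum on the right is at most $CI_j$. Since $u$ and $g$ are bounded, it is also at most $CI_j^{1/2}$. Thus
\[
E_j\le C\min(I_j,I_j^{1/2})+Ct_j^2/\ell^2 .
\]
For $\beta\in(0,1/2)$ define
\[
\zeta=\sum_{j\ge0}w_j\1_{|\xi|\le t_j},\qquad
w_j=\begin{cases}\beta t_j^{-2\beta},&t_j<\ell,\\ \ell^{-2\beta}(\ell/t_j)^4,&t_j\ge\ell .\end{cases}
\]
Uniformly in $\beta$ and $\ell$, the function $\zeta$ is comparable to $(1+|\xi|)^{-2\beta}$ for $|\xi|\le\ell$, and to $\ell^{4-2\beta}|\xi|^{-4}$ for $|\xi|\ge\ell$. So \eqref{e:WP} holds with a constant independent of $\beta$ and $\ell$. On $\Omega_j$ we have $w_j\le C\beta\zeta$ if $t_j<\ell$, and $w_j\le C\zeta$ otherwise. Hence the finite number $T=\int\zeta g^2\,\di\xi$ satisfies
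\[
T\le C\sum_jw_jE_j\le C\beta T+C\ell^{-\beta}T^{1/2}+C\ell^{-2\beta}.
\]
Fix $\beta$ with $C\beta\le1/2$. Then $T\le C\ell^{-2\beta}$.

It follows that $g(0)\le C\ell^{-\beta}$, and that the integral of $g^2$ over any disc of radius $t\le\ell$ is at most $C(t/\ell)^{2\beta}$. By \eqref{e:grad}, Morrey's theorem \cite[Theorem 7.19]{GT} gives the H\"older estimate.
\end{proof}

\medskip\noindent
\textbf{Step 6.} We construct the limit process.

Let $f\in C_b(\R^2)$ and $s>0$. Apply the preceding steps to the table $\cT_n$, the function $f(\cdot/\sqrt n)$ and $\lambda=s/n$. Put
\[
U^n_sf(\xi)=u(\sqrt n\xi),\qquad g_n(\xi)=\sqrt n\,g(\sqrt n\xi).
\]
The operator $U^n_s$ is positive and $U_s^n1=1$. We have $|\nabla U^n_sf|\le Cg_n$, and by Lemma \ref{l:hol}
\begin{equation}\label{e:equi}
|U^n_sf(\xi)-U^n_sf(\xi')|\le C\|f\|_\infty(\sqrt s\,|\xi-\xi'|)^\beta .
\end{equation}
Let $\langle\cdot,\cdot\rangle_n$ be the scalar product in $L^2(m_n)$. For $f\in C_c$ and $\chi\in C^1_c$, the estimates \eqref{e:energy} and \eqref{e:flux} become
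\begin{align}
\|g_n\|_2^2&\le Cs\langle U^n_sf,f-U^n_sf\rangle_n+o(1),\label{e:a}\\
s|\langle\chi,f-U^n_sf\rangle_n|&\le C(\|\nabla\chi\|_2+o(1))\|g_n\|_2 .\label{e:b}
\end{align}
The terms $o(1)$ are uniform over all $\kappa$-tables, hence also over translations of $f$ and $\chi$.

Taking $f=\chi$ and combining the two estimates, we get
\[
s\langle\chi-U^n_s\chi,\chi-U^n_s\chi\rangle_n\le C\|\nabla\chi\|_2^2+o(1).
\]
Suppose that $0\le\chi\le1$ and $\Lip\chi\le\sqrt s$. If $|\chi-U^n_s\chi|\ge t$ at some point, then by \eqref{e:equi} it is at least $t/2$ on a disc of radius $ct^{1/\beta}/\sqrt s$. Therefore
\begin{equation}\label{e:cut}
\limsup_{n\to\infty}\|\chi-U^n_s\chi\|_\infty\le C\|\nabla\chi\|_2^{\beta/(1+\beta)},
\end{equation}
again uniformly over translations.

In the plane there are cutoff functions $\chi$, equal to $1$ near the origin, with $\|\nabla\chi\|_2$ arbitrarily small. This norm is invariant under dilations. Center a large dilation of such a $\chi$ at a distant point. Then \eqref{e:cut} shows that, for $f\in C_0(\R^2)$, the functions $U_s^nf$ are small outside a large disc, uniformly in large $n$. Also $\|U^n_s-U^n_{s'}\|\le C|s-s'|/\min(s,s')$.

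By \eqref{e:equi} and a diagonal argument, there is thus a subsequence along which
\[
m_n\to\rho\,\di\xi,\qquad\|U^n_sf-U_sf\|_\infty\to0\quad\text{for all }f\in C_0(\R^2),\ s>0 .
\]
Here $c\le\rho\le C$, and the $U_s$ are positive contractions of $C_0(\R^2)$. Large dilations in \eqref{e:cut} show that the kernel of $U_s$ has mass one. Small dilations show that, as $s\to\infty$, it concentrates near the starting point, uniformly in that point. So $\|U_sf-f\|_\infty\to0$ as $s\to\infty$.

On bounded functions on $M$, the operators $\mathbf V_\lambda H=(1-z)\sum_kz^kH\circ F^k$ satisfy
\[
\lambda'\mathbf V_\lambda-\lambda\mathbf V_{\lambda'}=(\lambda'-\lambda)\mathbf V_\lambda\mathbf V_{\lambda'}.
\]
By \eqref{e:psip} and Lemma \ref{l:hol}, $\E_x[V\circ F^k]=\E_xu(X(k))+O(\lambda^{\beta/2})$, uniformly in $x$ and $k$. Taking $\E_x$ in the identity and passing to the limit, we find $s'U_s-sU_{s'}=(s'-s)U_sU_{s'}$. By the Hille--Yosida theorem, $U_s/s$ is the resolvent of a conservative Feller process $Y$. Its generator $\mathcal A$ is given by $\mathcal AU_sf=s(U_sf-f)$.

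Put $Y_n=X([n\cdot])/\sqrt n$. We use the following case of \cite[Chapter 4, Theorem 8.2 and Corollary 8.6]{EK}. Suppose that $Y_n(0)\Rightarrow Y(0)$. Suppose that for each $h$ in the domain of $\mathcal A$ there are uniformly bounded adapted processes $\Xi_n,\Phi_n$ such that $\Xi_n(t)-\int_0^t\Phi_n$ is a martingale and, for each $T$,
\begin{equation}\label{e:EK}
\E\sup_{t\le T}\big(|\Xi_n(t)-h(Y_n(t))|+|\Phi_n(t)-\mathcal Ah(Y_n(t))|\big)\to0 .
\end{equation}
Then $Y_n\Rightarrow Y$ in $D([0,\infty),\R^2)$.

For $h=U_sf$ take
\[
\Phi_n(t)=s\big(v\circ F^{[nt]}-f(Y_n(t))\big),\qquad\Xi_n(t)=v\circ F^{[nt]}+\big(t-[nt]/n\big)\Phi_n(t).
\]
The martingale property under $\Pb_{x_n}$ is \eqref{e:mart}. By \eqref{e:psip} and Lemma \ref{l:hol},
\[
\E_{x_n}\max_{k\le nT}|\psi\circ F^k|=O(n^{1/p-\beta/2}),
\]
which tends to zero for large $p$. This gives \eqref{e:EK}, so $Y_n\Rightarrow Y$. The jumps of $Y_n$ are at most $L/\sqrt n$, hence $Y$ has continuous paths.

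Suppose now that the table is fixed. Condition $\Pb_x$ on an event determined by $X(-j),\dots,X(j)$. The martingale property still holds from time $j/n$ on, and \eqref{e:EK} is preserved. So the limit is the same. By Lemma \ref{l:exp}, the indicators of such events span a dense subspace of $L^1(\mu)$. This proves the assertion about absolutely continuous initial distributions.

\medskip\noindent
\textbf{Step 7.} It remains to show that $Y=Y^{A,\rho}$ for some $A$.

By \eqref{e:rev}, the operators $U_s$ are symmetric in $L^2(\rho\,\di\xi)$. Let $\langle\cdot,\cdot\rangle_\rho$ be the scalar product of this space and $\cE$ the associated Dirichlet form. For $f\in C_c$ and $h=U_sf$ we have $\cE(h,h)=s\langle h,f-h\rangle_\rho$. By \eqref{e:a} and Fatou's lemma, $\limsup\|g_n\|_2^2\le C\cE(h,h)$. Consequently, using \eqref{e:b},
\begin{equation}\label{e:two}
\|\nabla h\|_2^2\le C\cE(h,h),\qquad s|\langle\chi,f-h\rangle_\rho|\le C\|\nabla\chi\|_2\,\cE(h,h)^{1/2}.
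\end{equation}
The functions $h$ are dense in the domain of $\cE$. So this domain lies in $H^1$, and the first inequality holds on all of it.

Take $f=\chi\in C_c^1$ in the second inequality. By the spectral theorem, $\cE(U_s\chi,U_s\chi)\le s\langle\chi,\chi-U_s\chi\rangle_\rho$. Hence $s\langle\chi,\chi-U_s\chi\rangle_\rho\le C\|\nabla\chi\|_2^2$ for all $s$. Letting $s\to\infty$, we see that $\chi$ is in the domain and $\cE(\chi,\chi)\le C\|\nabla\chi\|_2^2$. So $\cE$ has domain $H^1$ and is comparable to $\|\nabla\cdot\|_2^2$.

Since $Y$ is continuous and conservative, $\cE$ is strongly local \cite[Theorem 4.5.3]{FOT}. By the Beurling--Deny formula \cite[Theorem 3.2.3]{FOT}, there is a symmetric matrix of measures $\nu_{ij}$ such that
\[
\cE(\chi,\chi)=\frac12\sum_{i,j}\int\partial_i\chi\,\partial_j\chi\,\di\nu_{ij},\qquad\chi\in C_c^\infty .
\]
Apply the comparison to $\chi\cos(t\langle\ee,\xi\rangle)$ and $\chi\sin(t\langle\ee,\xi\rangle)$, with $\ee$ a unit vector. Add the results and let $t\to\infty$. This shows that $\nu=A\,\di\xi$ with $cI\le A\le CI$. Thus $\cE$ is the form \eqref{e:form}. The resolvents of $Y$ and $Y^{A,\rho}$ are continuous and agree almost everywhere, so the two processes coincide. \qed

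\section{Proof of Theorem \ref{t:mem}}\label{s:mem}

We first prove a uniqueness statement for the periodic table. Let $\Gamma$ be the lattice of periods of $\cT^0$. Let $M^0$ be the union of the $M_x$ over a set of representatives of $\cT^0/\Gamma$.

For a function $H$ on the phase space of $\cT^0$, let $\|H\|_x$ be the supremum of $|\int_WH\,\di\omega|$ over the regular fronts on $x$. Put $H^\delta=\eta_\delta*(H\1_{M_x})$ on each $M_x$, and $\bar H(x)=\E_xH$. Define the \emph{flux}
\[
\cJ(H)=\int_{M^0}(X(1)-X(0))\Big(H\circ F-\frac{\bar H(X(0))+\bar H(X(1))}2\Big)\,\di\mu\in\R^2 .
\]
Let $H_n$ be functions that, for each $x$, are defined and bounded on $M_x$ once $n$ is large. We say that they have \emph{slope} $p\in\R^2$ if, for all $x\in\cT^0$ and $l\in\Gamma$:
\begin{enumerate}
\item[(a)] $\limsup_n\|H_n\|_x<\infty$ and $\lim_{\delta\to0}\limsup_n\|H_n^\delta-H_n\|_x=0$;
\item[(b)] $\sup_{M_x}|H_n\circ F-H_n|\to0$;
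\item[(c)] $\|H_n(\cdot+l)-H_n-\langle p,l\rangle\|_x\to0$.
\end{enumerate}
In (c) the shift acts on the scatterer and leaves $(\omega,\alpha)$ unchanged.

\begin{lem}\label{l:cell}
There is a matrix $B$, depending only on $\cT^0$, such that $\cJ(H_n)\to Bp$ for every sequence with slope $p$.
\end{lem}

\begin{proof}
Sequences with a slope are stable under linear combinations and under passing to subsequences. By (a), their fluxes are bounded. So it suffices to prove that $\cJ(H_n)\to0$ if $p=0$. Indeed, the limit then exists for every slope and is a linear function of it.

Let $p=0$, and let $S\subset M_x$ be determined by $X(0)$ and $X(1)$. By (b), for fixed $K$,
\[
\int_SH_n\circ F\,\di\mu=\frac1K\sum_{k=1}^K\int_SH_n\circ F^k\,\di\mu+o(1).
\]
The measures $F^k_*(\mu|_S)$ are mixtures of regular fronts of weight at most $C$. By (c), we may replace $H_n$ on the right by the periodic function that equals $H_n$ on $M^0$, at the cost $o(1)$. By (a), we may then replace this function by its mollification. The cost of that is small with $\delta$, uniformly in $K$ and in large $n$.

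For fixed $\delta$ the mollified functions are uniformly bounded, again by (a). The billiard map on $\cT^0/\Gamma$ is ergodic by Sinai's theorem \cite[Chapter 6]{CM}. So the projections of $K^{-1}\sum_{k=1}^KF^k_*(\mu|_S)$ to the quotient converge in total variation to a multiple of $\mu$.

Let $n\to\infty$, then $K\to\infty$, then $\delta\to0$. We obtain
\[
\int_SH_n\circ F\,\di\mu-c_n\mu(S)\to0,
\]
where $c_n$ is the mean of $H_n$ over $M^0$. Taking $S=M_x$ and using (b), we also get $\bar H_n(x)-c_n\to0$. Hence $\cJ(H_n)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mem}]
Clearly $\rho=\rho^0$ on $O$. Passing to a subsequence, we are in the setting of Step 6. Fix $f\in C_c$, $s>0$ and $\chi\in C_c^\infty(O)$. Put $h=U_sf$, and use the notation $V,u,g$ for the table $\cT_n$. By \eqref{e:a}, $\int g^2\,\di\xi$ is bounded in $n$.

Fix a compact neighborhood $K\subset O$ of the support of $\chi$. Call $l\in\Gamma\cap\sqrt nK$ \emph{good} if $\cT_n$ and $\cT^0$ coincide within distance $t_n$ of $l$, and \emph{bad} otherwise. If $t_n\to\infty$ slowly enough, there are $o(n)$ bad points. By the Cauchy--Schwarz inequality,
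\begin{equation}\label{e:bad}
\sum_{l\in\Gamma\cap\sqrt nK}g(l)=O(\sqrt n),\qquad\sum_{l\text{ bad}}g(l)=o(\sqrt n).
\end{equation}
For a smooth $\zeta$ supported in the support of $\chi$, define on the phase space of $\cT^0$
\[
H_n^\zeta=\frac1{\sqrt n}\sum_{l\text{ good}}\zeta(l/\sqrt n)\big(V(\cdot+l)-u(l)\big).
\]
We claim that this sequence has the slope $|\Gamma|^{-1}\int\zeta\nabla h\,\di\xi$, where $|\Gamma|$ is the area of a cell.

Property (a) follows from Lemma \ref{l:front} and \eqref{e:bad}. Property (b) follows from \eqref{e:mart}, since $\sqrt n\lambda\to0$. For (c), fix $l'\in\Gamma$ and shift the index of summation. Then $H^\zeta_n(\cdot+l')-H^\zeta_n$ is the sum of the constant
\[
\frac1{\sqrt n}\sum_{l\text{ good}}\zeta(l/\sqrt n)\big(u(l+l')-u(l)\big)
\]
and of $n^{-1/2}\sum_lc_l(V(\cdot+l)-u(l))$. The coefficients $c_l$ are bounded, and they are $O(n^{-1/2})$ unless $l$ or $l-l'$ is bad. By \eqref{e:bad}, the second term tends to zero in each $\|\cdot\|_x$. In the first term we may include the bad points and sum by parts. Its limit is
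\[
-|\Gamma|^{-1}\int h\langle\nabla\zeta,l'\rangle\,\di\xi=|\Gamma|^{-1}\int\zeta\langle\nabla h,l'\rangle\,\di\xi ,
\]
which proves the claim.

Now apply \eqref{e:flux} to $\chi(\cdot/\sqrt n)$. Its left-hand side tends to $s\langle\chi,f-h\rangle_\rho=\cE(h,\chi)$. Split the right-hand side over the cells $l\in\Gamma$. Each cell contributes $O(n^{-1/2}g(l))$, so the bad cells are negligible. In a good cell, replace $\chi_1-\chi_0$ by $n^{-1/2}\langle\nabla\chi(l/\sqrt n),X(1)-X(0)\rangle$. The error is $O(n^{-1}g(l))$, and the sum of these errors is negligible too. Since $\cJ$ vanishes on constants, Lemma \ref{l:cell} gives
\[
\cE(h,\chi)=\lim_{n\to\infty}\sum_{i=1}^2\cJ_i\big(H_n^{\partial_i\chi}\big)=|\Gamma|^{-1}\int\langle B\nabla h,\nabla\chi\rangle\,\di\xi .
\]
By density this holds for all $h\in H^1$, in particular for $h=\chi$. The oscillating test functions of Step 7 now show that $A=A^0:=|\Gamma|^{-1}(B+B^T)$ almost everywhere in $O$.
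\end{proof}

\section{Proofs of Corollary \ref{c:skew} and Theorem \ref{t:conv}}\label{s:last}

\begin{proof}[Proof of Corollary \ref{c:skew}]
In both cases Theorem \ref{t:mem} determines every limit pair almost everywhere. So the convergence follows from Theorem \ref{t:main}.

In the second case, let $f$ be a bounded continuous function of $\xi_1$. Let $h(\xi_1)$ be the bounded weak solution of
\[
s\rho h-\tfrac12(\rho\sigma^2h')'=s\rho f,
\]
where $\rho=\rho_\pm$ and $\sigma=\sigma_\pm$ on the two half-lines. The coefficient $A_{21}$ depends only on $\xi_1$, so $h$ also solves the planar resolvent equation. That equation has only one bounded weak solution. Hence $Y_1$ is the one-dimensional diffusion with variances $\sigma_\pm^2$ and the gluing condition
\[
\rho_+\sigma_+^2h'(0+)=\rho_-\sigma_-^2h'(0-).
\]
In the variable $\xi_1/\sigma_{\sgn\xi_1}$ the variances become $1$, and the one-sided derivatives get the weights $\rho_\pm\sigma_\pm$. This is the generator of the SBM with parameter \eqref{e:gamma}.
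\end{proof}

\begin{lem}\label{l:glue}
Let $D\subset\R^2$ be closed, and assign a $\kappa_1$-table to each connected component of its complement. There is a $\kappa$-table that coincides with the assigned table in each component, at distances greater than $30/\kappa_1$ from $D$. The number $\kappa$ depends only on $\kappa_1$.
\end{lem}

\begin{proof}
Keep those scatterers of each table that lie in its component, at distance at least $1$ from $D$. For a small $\ve=\ve(\kappa_1)$, add all the discs of $\ve\cT^*$ that are within $20/\kappa_1$ of $D$ and at distance at least $\ve$ from the scatterers kept. Only \textbf{A}$_3$ needs checking.

Take a segment of length $4/\kappa_1$. If it is farther than $5/\kappa_1$ from $D$, it passes deep inside a scatterer that was kept. Otherwise it lies within $9/\kappa_1$ of $D$. The scatterers kept are $\kappa_1$-separated and have diameter at most $2/\kappa_1$. So the segment has a part of length $\kappa_1/4$ at distance at least $\kappa_1/4$ from all of them. For small $\ve$ this part passes deep inside one of the added discs.
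\end{proof}

\begin{proof}[Proof of Theorem \ref{t:conv}]
Let $c_*$ be the constant of Example \ref{ex:hex}. Fix a compact interval $I\subset(0,\infty)$. Call a pair \emph{elementary} if it has the form $(t(\xi)\,\mathrm{Id},c_*/t(\xi))$, where $t$ takes values in $I$ and is constant on the cells of a locally finite partition into polygons. By Lemma \ref{l:glue} and Theorems \ref{t:main} and \ref{t:mem}, every elementary pair is the limit of $\kappa$-tables, with $\kappa$ depending only on $I$.

We use standard properties of $G$-convergence of symmetric matrix fields with fixed ellipticity bounds, see \cite{Sp} and \cite[Chapters 1 and 5]{JKO}. This convergence is metrizable and local, and it follows from convergence almost everywhere. Rapidly oscillating periodic fields $G$-converge to their homogenized matrix.

Let $A_j$ $G$-converge to $A$, and let $\rho_j\to\rho$ weakly$^*$. Then the resolvents of $Y^{A_j,\rho_j}$, applied to $f\in C_c$, converge locally uniformly to those of $Y^{A,\rho}$. Indeed, these functions are equicontinuous and bounded in $H^1$, and each limit point solves the limit equation.

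By Steps 6 and 7, a sequence of $\kappa$-tables converges to a pair exactly when the measures $m_n$ and the functions $U^n_sf$ converge to the corresponding objects. A diagonal argument therefore shows that every pair in the closure of the elementary pairs is a limit of $\kappa$-tables. It remains to show that the given pair is in this closure, for a suitable $I$.

First let the pair be constant. Choose orthonormal coordinates in which $A=\operatorname{diag}(a_1,a_2)$. Following Marino and Spagnolo \cite{MS}, take $t(\xi)=t_1(j\xi_1)t_2(j\xi_2)$, where $t_1,t_2$ are positive periodic step functions. Let $h_i$ be the mean of $1/t_i$, and let $k_i$ be $h_i$ times the mean of $t_i$. The corrector in each coordinate direction depends only on that coordinate. So, as $j\to\infty$, the elementary pairs converge to
\[
\Big(\frac1{h_1h_2}\operatorname{diag}(k_2,k_1),\ c_*h_1h_2\Big).
\]
Functions $t_i$ with two values realize any $h_i>0$ and $k_i\ge1$. Choose
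\[
h_1=1,\qquad h_2=\rho/c_*,\qquad k_2=\rho a_1/c_*,\qquad k_1=\rho a_2/c_* .
\]
This is possible because $\rho a_i\ge c_*$, and it produces $(A,\rho)$. The values of $t$ lie in an interval $I$ that depends only on the bounds for $A$ and $\rho$.

By locality, the closure contains all pairs that obey these bounds, satisfy $\rho A\ge c_*\mathrm{Id}$, and are constant on the squares of a grid. A general pair is the almost everywhere limit of its averages $(\bar A,\bar\rho)$ over the squares of finer and finer grids. By Jensen's inequality,
\[
\bar\rho\bar A\ge c_*\,\bar\rho\;\overline{1/\rho}\;\mathrm{Id}\ge c_*\mathrm{Id}.
\]
So these averages lie in the closure, and hence so does $(A,\rho)$.
\end{proof}

\end{document}
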